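\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm,algpseudocode}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\mI}{\mathbf{I}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\sqn}[1]{\lVert #1\rVert^2}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\sg}{\hat\nabla}
\DeclareMathOperator{\dist}{dist}

\title{Optimal Rates in Nearly Linear Time for Non-Smooth\\
Convex Stochastic Optimization under Differential Privacy}
\author{Claude}
\date{Autonomous unpublished manuscript}

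\begin{document}
\maketitle

\begin{abstract}
We study differentially private minimization of a convex Lipschitz population
risk, given $n$ samples in dimension $d$. For smooth losses, the optimal excess
risk is known to be attainable with $n$ gradient computations. For non-smooth
losses, nearly linear complexity was known only for $d\lesssim\sqrt n$, and the
best bound at $d=n$ was about $n^{4/3}$. We remove this polynomial gap in every
dimension: (i) we give a single-pass algorithm that computes exactly $n$
subgradients and is optimal up to a factor $\log^{3/2}n$ in the privacy term of
the risk; (ii) we show that a multi-pass version attains the optimal risk up to a
universal constant with $\cO(n\log^5n)$ subgradients. The method handles
privacy noise with an error-feedback structure resembling that of optimal
algorithms for time-varying networks. Its analysis bounds the total effect of the noise by the growth of
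the entropy of the iterates, which is only logarithmic in the number of
iterations.
\end{abstract}

\section{Introduction}

This paper is about private stochastic convex optimization. We are given a
dataset $S=(\xi_1,\ldots,\xi_n)$ of independent samples from an unknown
distribution $\cD$ and a closed convex set $\cX\subset\R^d$, and we want to solve
\begin{equation}\label{eq:main}
  \min_{x\in\cX}\Bigl[p(x)=\E_{\xi\sim\cD}f(x,\xi)\Bigr].
\end{equation}
The algorithm accesses the data through subgradients of the losses
$f(\cdot,\xi_i)$, and its output $x_o$ must be differentially private
\citep{dwork06}. Accuracy is measured by the excess risk
$\E p(x_o)-\min_\cX p$, and complexity by the number of subgradient computations.

\subsection{Private Optimization}

Problem~\eqref{eq:main} is the basic model of learning from sensitive records,
and its statistical side is well understood. For $M$-Lipschitz losses and a
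solution of norm at most $R$, the optimal excess risk under
$(\varepsilon,\delta)$-differential privacy is of order
\begin{equation}\label{eq:rate}
  MR\left(\frac1{\sqrt n}+\frac{\sqrt{d\log(1/\delta)}}{\varepsilon n}\right)
\end{equation}
in the usual range of parameters \citep{bassily14,bassily19}. Without privacy, one
pass of the stochastic subgradient method attains the first term. The
computational question is whether privacy makes the problem substantially more
expensive than that.

\subsection{Non-smooth Setting}

For sufficiently smooth losses it does not: \citet{feldman20}
attain~\eqref{eq:rate} with $n$ gradients. Their proof uses the non-expansiveness
of a gradient step, which keeps the influence of one sample small. This property
fails for non-smooth losses, where replacing one sample can move the output of
the subgradient method by a constant fraction of $R$ \citep{bassily20}. One can
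smooth the losses first, but the known ways of doing so cost a factor polynomial
in $n$ or $d$. Whether nearly linear complexity is possible without smoothness
was left open by \citet{feldman20}.

\subsection{Related Work and Main Contributions}

Let $\varepsilon$ be constant and ignore logarithms. For non-smooth losses, the
rate~\eqref{eq:rate} was attained with $n^2$ subgradients by \citet{feldman20} and
\citet{bassily20}, with $n^{3/2}$ by \citet{asi21}, and with $n^{11/8}$ by
\citet{kulkarni21}. The strongest result we know is that of \citet{carmon23}. Its
complexity is nearly linear for $d\lesssim\sqrt n$ and grows to $n^{4/3}$ at
$d=n$. Nearly linear complexity is also known for the special case of generalized
linear losses \citep{bassily21}. Table~\ref{tab:main} summarizes the situation.
Our contributions are the following.
\begin{enumerate}
\item[\bf(i)] We give a single-pass algorithm for general non-smooth losses
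(Theorem~\ref{thm:single}). Its statistical error is optimal, and its privacy
error is optimal up to a factor $\cO(\log^{3/2}n)$.
\item[\bf(ii)] We attain the rate~\eqref{eq:rate} up to a universal constant with
$\cO(n\log^5n)$ subgradients in every dimension (Theorem~\ref{thm:opt}). We also
prove a counterpart for empirical risk minimization (Theorem~\ref{thm:erm}).
\end{enumerate}
Our method resembles the algorithm of \citet{kovalev24} for non-smooth
optimization over time-varying networks. It combines momentum with an inexact
communication step by storing the error of that step in a memory variable. A
private release can be viewed as such an inexact step.

\begin{table}[t]
\centering
\caption{Algorithms that attain the rate~\eqref{eq:rate} with linear complexity,
both up to logarithmic factors, for constant $\varepsilon$.}
\label{tab:main}
\begin{tabular}{ccc}
\toprule
 & \bf Smooth losses & \bf Non-smooth losses\\
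\midrule
$d\lesssim\sqrt n$ & \citet{feldman20} & \citet{carmon23}\\
arbitrary $d$ & \citet{feldman20} &
\bf Theorems~\ref{thm:single} and~\ref{thm:opt} (this paper)\\
\bottomrule
\end{tabular}
\end{table}

\section{Notation and Assumptions}

We write $\norm\cdot$ for the Euclidean norm, $\mI$ for the $d\times d$ identity
matrix, and $\Pi$ for the projection onto $\cX$, and we set
$\dist(x)=\norm{x-\Pi(x)}$. The empirical risk is
$p_S(x)=\frac1n\sum_{i=1}^nf(x,\xi_i)$. The symbols $\cO(\cdot)$ and
$\Omega(\cdot)$ hide universal constants only. In the theorems, $n\ge2$.

\subsection{Objective Function}

\begin{assumption}\label{ass:cvx}
For every $\xi$, the function $f(\cdot,\xi)\colon\R^d\to\R$ is convex and
$M$-Lipschitz, where $M>0$. The risk $p$ is finite.
\end{assumption}

\begin{assumption}\label{ass:sol}
The set $\cX$ contains the origin, and problem~\eqref{eq:main} has a solution
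$x^*$ with $\norm{x^*}\le R$, where $R>0$.
\end{assumption}

A subgradient oracle is any measurable map with
$\sg f(x,\xi)\in\partial_xf(x,\xi)$. By Assumption~\ref{ass:cvx},
$\norm{\sg f(x,\xi)}\le M$. Like the methods based on randomized smoothing
\citep{kulkarni21,carmon23}, ours may call the oracle outside $\cX$.

\subsection{Differential Privacy}

Two datasets are neighbors if they differ in one entry. Let $D_a$ denote the
R\'enyi divergence of order $a$.

\begin{definition}[\citealp{bun16}]
An algorithm $\cA$ is $\rho$-zero-concentrated differentially private
($\rho$-zCDP) if $D_a(\cA(S)\,\|\,\cA(S'))\le\rho a$ for all neighbors $S,S'$ and
all $a>1$.
\end{definition}

We use the following facts from \citet{bun16}.
\begin{enumerate}
\item[\bf(P1)] $D_a(\cN(\mu,s^2\mI)\,\|\,\cN(\mu',s^2\mI))=a\sqn{\mu-\mu'}/(2s^2)$.
\item[\bf(P2)] Consider two random sequences. If, given any common history, the
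laws of their $k$-th elements have divergence at most $c_k$, then the sequences
have divergence at most $\sum_kc_k$. Post-processing does not increase $D_a$.
\item[\bf(P3)] Under $\rho$-zCDP, datasets that differ in $k$ entries give
divergence at most $\rho k^2a$.
\item[\bf(P4)] $\rho$-zCDP implies
$(\rho+2\sqrt{\rho\ln(1/\delta)},\delta)$-differential privacy for every
$\delta\in(0,1)$.
\end{enumerate}
Throughout, $\rho\in(0,1]$. By (P4), for $\varepsilon\le1\le\ln(1/\delta)$ the
choice $\rho=\varepsilon^2/(9\ln(1/\delta))$ gives
$(\varepsilon,\delta)$-differential privacy. With this choice,
\eqref{eq:rate} is of order $MR\sqrt{\omega(n)}$, where
\begin{equation}\label{eq:omega}
  \omega(n)=\frac1n+\frac d{\rho n^2}.
\end{equation}

\section{Lower Bounds}

The benchmark for our results is the following known bound
\citep{nemirovski83,bassily14,bun16}. Appendix~\ref{app:lb} recalls the argument
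in our notation.

\begin{proposition}\label{prop:lb}
Let $\cX$ be the ball of radius $R$ centered at the origin. For every $\rho$-zCDP
algorithm, there is a problem satisfying Assumptions~\ref{ass:cvx}
and~\ref{ass:sol} on which its excess risk is
$\Omega(MR\min\{1,\sqrt{\omega(n)}\})$.
\end{proposition}

An algorithm that computes $K$ subgradients sees at most $K$ samples, so its
worst-case excess risk is $\Omega(MR/\sqrt K)$ even without privacy. Hence, for
$d\le\rho n$, the optimal risk requires $\Omega(n)$ subgradient computations.

\section{Optimal Algorithm}

\subsection{Unconstrained Reformulation}

Our analysis tracks the entropy of the iterates, which projections can destroy.
We therefore replace the constraint with an exact penalty. If a function $P$ is
$B$-Lipschitz, then
\begin{equation}\label{eq:penalty}
  P(\Pi(x))\le P(x)+B\dist(x)\quad\text{for all }x\in\R^d,
\end{equation}
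with equality on $\cX$. So it suffices to minimize over $\R^d$ a function of the
form
\begin{equation}\label{eq:F}
  F(x)=\E_\xi f(x,\xi)+\psi(x),
\end{equation}
and to project the result. Here $\psi$ is convex, does not depend on the data, and
is $(G-M)$-Lipschitz for some $G\ge M$. A subgradient of $\dist$ costs one
projection.

\subsection{New Algorithm and its Convergence}

\begin{algorithm}[t]
\caption{}
\label{alg}
\begin{algorithmic}[1]
\State {\bf input:} $x_{\rm in}\in\R^d$, indices $i_1,\ldots,i_K\in\{1,\ldots,n\}$,
function $\psi$
\State {\bf parameters:} $K,L\in\{1,2,\ldots\}$ and $\eta,\sigma>0$
\State draw independently $x^0,z^0\sim\cN(x_{\rm in},L\sigma^2\mI)$ and
$m_0^0,\ldots,m_{L-1}^0\sim\cN(0,\sigma^2\mI)$
\For{$k=1,\ldots,K$}
\State $y^{k-1}=z^{k-1}+\sum_{j=0}^{L-1}m_j^{k-1}$,\qquad
$x^k=(kx^{k-1}+y^{k-1})/(k+1)$\label{line:x}
\State $g^k=\sg f(x^k,\xi_{i_k})+\sg\psi(x^k)$\label{line:g}
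\State $z^k=z^{k-1}-\eta g^k$,\qquad $m_j^k=m_j^{k-1}-(\eta/L)g^k$ for
$j=0,\ldots,L-1$\label{line:step}
\State for every $j<L$ such that $2^j$ divides $k$, overwrite $m_j^k$ with a fresh
draw from $\cN(0,\sigma^2\mI)$\label{line:refresh}
\State if $2^L$ divides $k$, add to $z^k$ a fresh draw from
$\cN(0,\frac{\sigma^2}{4L}\mI)$\label{line:epoch}
\EndFor
\State {\bf output:} $x_o=\Pi(x^K)$
\end{algorithmic}
\end{algorithm}

Our method is Algorithm~\ref{alg}. In all our applications, an iteration uses one
subgradient of a loss, one projection, and $\cO(d\log n)$ arithmetic operations.
Theorem~\ref{thm:single} covers a single pass over the data, in which
line~\ref{line:epoch} is never triggered. Theorems~\ref{thm:opt}
and~\ref{thm:erm} use several passes to remove the logarithmic factor from the
risk. The proofs are in Appendix~\ref{app:thm}.

\begin{theorem}\label{thm:single}
Let Assumptions~\ref{ass:cvx} and~\ref{ass:sol} hold. Run Algorithm~\ref{alg} with
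$x_{\rm in}=0$, $K=n$, $i_k=k$, $\psi=M\dist$, and
\[
  L=\lfloor\log_2n\rfloor+1,\qquad
  \eta=\frac R{2M\sqrt{n+34dL^2\ln(3n+3)/\rho}},\qquad
  \sigma^2=\frac{64\eta^2M^2L}\rho .
\]
Then the algorithm is $\rho$-zCDP, computes exactly $n$ subgradients, and
satisfies
\[
  \E p(x_o)-p(x^*)\le\frac{4MR}{\sqrt n}
  +\frac{24MRL\sqrt{d\ln(3n+3)}}{n\sqrt\rho}.
\]
\end{theorem}

\begin{theorem}\label{thm:opt}
Let Assumptions~\ref{ass:cvx} and~\ref{ass:sol} hold. There is a $\rho$-zCDP
algorithm, consisting of restarts of Algorithm~\ref{alg}, that computes
$\cO(n\log^5n)$ subgradients and returns $x_o\in\cX$ with
\[
  \E p(x_o)-p(x^*)=\cO\left(\frac{MR}{\sqrt n}+\frac{MR\sqrt d}{n\sqrt\rho}\right).
\]
\end{theorem}

\begin{theorem}\label{thm:erm}
Let Assumption~\ref{ass:cvx} hold and $0\in\cX$. There is a $\rho$-zCDP algorithm
that computes $\cO(n\log^4n+\rho n^2/d)$ subgradients and has the following
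property. For every dataset $S$ such that $p_S$ has a minimizer over $\cX$ of norm
at most $R$, it returns $x_o\in\cX$ with
\[
  \E p_S(x_o)-\min_\cX p_S=\cO\left(\frac{MR\sqrt d}{n\sqrt\rho}\right).
\]
\end{theorem}

Without noise and memory variables, Algorithm~\ref{alg} is a subgradient method
that queries the oracle at the running average of its iterates. This form of
momentum is due to \citet{nesterov15} and \citet{cutkosky19}. We modify it in
three ways.
\begin{enumerate}
\item[\bf(i)] {\bf Error feedback.} In the analysis of \citet{kovalev24}, which
builds on \citet{kovalev21}, the variable updated by inexact communication is the
sum of an exactly updated sequence and a memory term. The squared norm of the
memory is part of the Lyapunov function. Our analysis has the same decomposition,
$y=z+\sum_jm_j$, and the same quadratic terms. The point $y$ is released, while
$z$ follows the noiseless recursion between executions of
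line~\ref{line:epoch}.
\item[\bf(ii)] {\bf One memory per time scale.} Memory $m_j$ is overwritten every
$2^j$ iterations. This is the schedule of tree aggregation
\citep{dwork10,chan11}, so each subgradient takes part in only $\cO(L)$ releases.
Unlike in tree aggregation, each noise vector is also moved by the subgradients
during its lifetime (line~\ref{line:step}). As a result, the inner products
$\ip{g^k}{m_j^{k-1}}$ cancel exactly in the Lyapunov function.
\item[\bf(iii)] {\bf Entropy in place of contraction.} \citet{kovalev24} control
their memory by the contraction of the gossip step. Here, overwriting a memory
may instead increase the Lyapunov function by up to $\theta d/2$, where
$\theta=L\sigma^2/\eta$, and this happens about $2K$ times. However, each
increase is at most $\theta$ times the accompanying gain in the entropy of the
state $(x,z,m)$. Line~\ref{line:step} cannot lose entropy, because it shifts
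$(z,m)$ by a function of $x$ and thus preserves volume, \emph{however
discontinuous the subgradient is}. Line~\ref{line:x} loses only $d\ln(K+1)$ over
the whole run. So all the overwrites together cost $\cO(\theta d\log K)$ rather
than $\cO(\theta dK)$.
\end{enumerate}
Resampling auxiliary Gaussian variables is how thermostats work in molecular
dynamics \citep{andersen80,ceriotti09}, and Lyapunov functions of the form energy
minus entropy are standard for Langevin algorithms \citep{durmus19}. Tree
aggregation was combined with averaged query points by \citet{zhang22}, and
correlated noise was analyzed through virtual iterates by \citet{koloskova23},
in both cases for smooth losses. To our knowledge, the memory update in {\bf(ii)}
and its analysis in {\bf(iii)} are new. The restarts behind
Theorem~\ref{thm:opt} follow the localization technique of \citet{feldman20}.

\subsection{Comparison with the Existing Results}

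\begin{table}[t]
\centering
\caption{Private algorithms for non-smooth losses, for $d\le n$ and constant
$M,R,\varepsilon$. Factors logarithmic in $n$ and $1/\delta$ are omitted.}
\label{tab:alg}
\begin{tabular}{lccc}
\toprule
\bf Algorithm & \bf Excess risk & \bf Subgradients & \bf Subgradients at $d=n$\\
\midrule
\citet{kairouz21} & $d^{1/4}/\sqrt n$ & $n$ & $n$\\
\citet{feldman20,bassily20} & $1/\sqrt n$ & $n^2$ & $n^2$\\
\citet{asi21} & $1/\sqrt n$ & $n^{3/2}$ & $n^{3/2}$\\
\citet{kulkarni21} & $1/\sqrt n$ & $n^{5/4}d^{1/8}$ & $n^{11/8}$\\
\citet{carmon23} & $1/\sqrt n$ & $n+(nd)^{2/3}$ & $n^{4/3}$\\
\midrule
\bf Theorems~\ref{thm:single} and~\ref{thm:opt} & $1/\sqrt n$ & $n$ & $n$\\
\bf Lower bounds & $1/\sqrt n$ & $n$ & $n$\\
\bottomrule
\end{tabular}
\end{table}

Table~\ref{tab:alg} compares the guarantees. The closest algorithm is the
tree-aggregation method of \citet{kairouz21}. Its analysis pays for the norm of
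the noise at every iteration, which causes the factor $d^{1/4}$ in the risk. The
closest guarantee is that of \citet{carmon23}. Theorem~\ref{thm:opt} extends their
nearly linear complexity from $d\lesssim\sqrt n$ to all $d$ and saves a factor of
about $n^{1/3}$ at $d=n$. Two remarks describe the scope of our results.
\begin{enumerate}
\item[\bf(i)] For $d\le\rho n/\log^3n$, Theorem~\ref{thm:single} is optimal up to
constants in both risk and complexity. For larger $d$, a logarithmic factor
remains in either the risk or the complexity. We do not know whether it can be
removed from both at once.
\item[\bf(ii)] \citet{menart25} state a lower bound of
$\Omega(\min\{\sqrt d/\alpha^2,\,d/\log(1/\alpha)\})$ subgradients for excess risk
$\alpha$. It concerns optimizers that see the data only through an oracle that
privatizes minibatches. Algorithm~\ref{alg} is not written in this form, because
it keeps noiseless subgradients across iterations. However, each of its releases
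could be recomputed from a noisy sum of subgradients at \emph{different},
previously released points, with a total overhead of $\cO(\log n)$.
Theorem~\ref{thm:single} therefore excludes a bound of this order for any oracle
that accepts such batches. It says nothing about batches with a single query
point.
\end{enumerate}

\newpage
\appendix
\part*{Appendix}

\section{Proof of Proposition~\ref{prop:lb}}\label{app:lb}

The bound $\Omega(MR/\sqrt n)$ holds without privacy \citep{nemirovski83}. For the
other term, draw $v$ uniformly from $\{\pm d^{-1/2}\}^d$ and set
$\beta=\min\{1,\sqrt{d/\rho}/(16n)\}$. Let $\xi=v$ with probability $\beta$ and
$\xi=0$ otherwise, and let $f(x,\xi)=-M\ip\xi x$. The excess risk of a point
$x\in\cX$ is $\beta M(R-\ip vx)$.

The dataset differs from the zero dataset in a binomial number of entries. By (P3)
with $a\to1$, the mutual information $I$ between $v$ and the output $x_o$
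satisfies
\[
  I\le\E\,\mathrm{KL}(\cA(S)\,\|\,\cA(0,\ldots,0))
  \le\rho(n^2\beta^2+n\beta)\le d/8.
\]
For fixed $x\in\cX$, we have $\E\exp(s\ip vx)\le\exp(s^2R^2/(2d))$. The
Donsker--Varadhan inequality then gives $\E\ip v{x_o}\le R\sqrt{2I/d}\le R/2$.
So the excess risk is at least $\beta MR/2$ for some $v$.\qed

\section{Proof of Theorems~\ref{thm:single}, \ref{thm:opt}
and~\ref{thm:erm}}\label{app:thm}

\subsection{Auxiliary Lemmas}\label{app:lem}

Assumption~\ref{ass:cvx} is in force throughout, and $\psi$ and $G$ are as
in~\eqref{eq:F}. The lemmas hold for all $n\ge1$ and are proved in
Appendix~\ref{app:proofs}. An \emph{epoch} is a set of iterations of the form
$\{e2^L+1,\ldots,(e+1)2^L\}$ with an integer $e\ge0$. We write
\[
  N=\lceil K/2^L\rceil,\qquad\Lambda=\ln(3K+3).
\]

\begin{lemma}\label{lem:privacy}
Fix the indices $i_1,\ldots,i_K$, and suppose that no index occurs more than
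$\kappa\ge1$ times in one epoch. Then Algorithm~\ref{alg} is $\rho$-zCDP if
\begin{equation}\label{eq:sigma}
  \sigma^2=16\eta^2G^2\kappa^2NL/\rho.
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:utility}
Suppose that $\xi_{i_1},\ldots,\xi_{i_K}$ are independent and identically
distributed, and define $F$ by~\eqref{eq:F} with their common law. Let $\sigma$ be
given by~\eqref{eq:sigma} for some $\kappa\ge1$. Then, for all $u\in\R^d$,
\begin{equation}\label{eq:utility}
  \E F(x^K)-F(u)\le\frac{\sqn{x_{\rm in}-u}}{\eta K}
  +\eta G^2\left(1+\frac{d\kappa^2N(32L^2\Lambda+2N)}{\rho K}\right).
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:erm}
Let $\varphi$ be convex, $M$-Lipschitz and independent of $S$, and let
$P=p_S+\varphi$. Let $x_{\rm in}\in\cX$ and $\tau>0$. Let $L\ge1$ be an integer
with $2^L\ge nL$, and set $K=4L^32^L$. There is a $\rho$-zCDP procedure that
computes at most $K$ subgradients and returns $w\in\cX$ such that, for every
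minimizer $u$ of $P$ over $\cX$,
\[
  \E P(w)-P(u)\le\frac{2\sqn{x_{\rm in}-u}}\tau
  +16\tau M^2\left(\frac2K+\frac{1224\,d}{\rho n^2}\right).
\]
\end{lemma}

For $c\in\cX$ and $\lambda>0$, we define
\begin{equation}\label{eq:prox}
  \hat w=\arg\min_{x\in\cX}\Bigl[p_S(x)+\frac\lambda2\sqn{x-c}\Bigr].
\end{equation}

\begin{lemma}\label{lem:prox}
We have $\norm{\hat w-c}\le M/\lambda$. There is a $\rho$-zCDP procedure that
computes $\cO(n\log^5(2n))$ subgradients and returns $w\in\cX$ with
\[
  \norm{w-c}\le M/\lambda\qquad\text{and}\qquad
  \E\sqn{w-\hat w}\le CM^2\omega(n)/\lambda^2,
\]
where $C$ is a universal constant.
\end{lemma}

The last lemma is the classical stability bound of \citet{bousquet02}.

\begin{lemma}\label{lem:stab}
Let $S\sim\cD^n$, and fix $c,u\in\cX$. Then
$\E p(\hat w)-p(u)\le\frac\lambda2\sqn{u-c}+\frac{2M^2}{\lambda n}$.
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:single}}

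Here $G=2M$ and $N=\kappa=1$, so $\sigma$ satisfies~\eqref{eq:sigma}, and privacy
follows from Lemma~\ref{lem:privacy}. We have $F=p+M\dist$, so $F(x^*)=p(x^*)$,
and $p(x_o)\le F(x^K)$ by~\eqref{eq:penalty}. Since $L^2\Lambda\ge1$,
Lemma~\ref{lem:utility} with $u=x^*$ gives
\[
  \E p(x_o)-p(x^*)
  \le\frac{R^2}{\eta n}+\frac{4\eta M^2}n\left(n+\frac{34dL^2\Lambda}\rho\right)
  =\frac{4MR}n\sqrt{n+\frac{34dL^2\Lambda}\rho}.
\]
The claim follows from $\sqrt{a+b}\le\sqrt a+\sqrt b$ and $\sqrt{34}<6$.\qed

\subsection{Proof of Theorem~\ref{thm:opt}}

Let $T=\lfloor\log_2n\rfloor$ and $\lambda=M\sqrt{\omega(n)}/R$. Take disjoint
parts $S_1,\ldots,S_T$ of the dataset, of sizes $n_t=\lfloor n/2^t\rfloor$. Then
$n_t\ge n/2^{t+1}$, so $\omega(n_t)\le4^{t+1}\omega(n)$.

Set $w_0=0$. For $t=1,\ldots,T$, apply Lemma~\ref{lem:prox} to $S_t$ with center
$w_{t-1}$ and parameter $\lambda_t=8^t\lambda$. Denote its output by $w_t$ and the
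exact minimizer~\eqref{eq:prox} by $\hat w_t$. Return $x_o=w_T$.

Each sample belongs to at most one part, so the algorithm is $\rho$-zCDP by (P2).
It computes $\sum_t\cO(n_t\log^5(2n_t))=\cO(n\log^5n)$ subgradients.

Put $\hat w_0=x^*$. The pair $(w_{t-1},\hat w_{t-1})$ is independent of $S_t$.
Therefore
\begin{align*}
  \E p(w_T)-p(x^*)
  &=\sum_{t=1}^T\E[p(\hat w_t)-p(\hat w_{t-1})]+\E[p(w_T)-p(\hat w_T)]\\
  &\overset{(a)}\le\sum_{t=1}^T\left(\frac{\lambda_t}2\E\sqn{\hat w_{t-1}-w_{t-1}}
    +\frac{2M^2}{\lambda_tn_t}\right)+\frac{2M^2}{\lambda_T}\\
  &\overset{(b)}\le4\lambda R^2
    +\sum_{t=1}^T\frac{(4C+2)M^2\omega(n_t)}{\lambda_t}+\frac{2M^2}{\lambda_T}\\
  &\overset{(c)}\le4\lambda R^2+\frac{(16C+10)M^2\omega(n)}\lambda,
\end{align*}
where (a) uses Lemma~\ref{lem:stab} and $\norm{w_T-\hat w_T}\le2M/\lambda_T$;
(b) uses Lemma~\ref{lem:prox}, $\lambda_{t+1}=8\lambda_t$ and
$1/n_t\le\omega(n_t)$; (c) uses $\sum_{t\ge1}4^{t+1}8^{-t}=4$ and $8^T\ge n$. By
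the choice of $\lambda$, the right-hand side is $\cO(MR\sqrt{\omega(n)})$.\qed

\subsection{Proof of Theorem~\ref{thm:erm}}

Let $L$ be the smallest positive integer such that $2^L\ge nL$ and
$K=4L^32^L\ge\rho n^2/d$. If $L>1$, then one of these conditions fails for $L-1$.
In the first case $2^L<2nL$, so $L=\cO(\log n)$ and $K=\cO(n\log^4n)$. In the
second case $K\le16\rho n^2/d$. This proves the complexity bound.

Apply Lemma~\ref{lem:erm} with $\varphi=0$, $x_{\rm in}=0$ and
$\tau=Rn\sqrt\rho/(M\sqrt d)$. Since $1/K\le d/(\rho n^2)$, both terms of its
bound are $\cO(MR\sqrt d/(n\sqrt\rho))$.\qed

\section{Proofs of Lemmas from Section~\ref{app:lem}}\label{app:proofs}

\subsection{Proof of Lemma~\ref{lem:privacy}}

The symbols $z^k$ and $m_j^k$ refer to the values at the end of iteration $k$. For
$j=0,\ldots,L$, define
\[
  y_j^k=z^k+\sum_{l=j}^{L-1}m_l^k,\qquad\eta_j=\eta(2-j/L)\le2\eta.
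\]
Thus $y_0^k=y^k$ and $y_L^k=z^k$, and line~\ref{line:step} subtracts $\eta_jg^k$
from $y_j$. Let $\nu(k)$ be the largest $j\le L$ such that $2^j$ divides $k$, with
$\nu(0)=L$. We show that the whole transcript
\[
  x^0,Y^0,\ldots,Y^K,\qquad\text{where }Y^k=(y_0^k,\ldots,y_{\nu(k)}^k),
\]
is $\rho$-zCDP. By line~\ref{line:x}, the points $x^1,\ldots,x^k$ are functions of
the part of the transcript that precedes $Y^k$. In particular, the output is a
function of the transcript. The law of $(x^0,Y^0)$ does not depend on the data.

Fix $k\ge1$. Let $j=\nu(k)$ and $B_k=\{k-2^j+1,\ldots,k\}$. If $j<L$, no element
of $B_k$ is divisible by $2^{j+1}$. So lines~\ref{line:refresh}
and~\ref{line:epoch} do not change $y_{j+1}$ during $B_k$, while $m_j$ is
overwritten at iteration $k$. This gives
\begin{equation}\label{eq:rel1}
  y_j^k=y_{j+1}^{k-2^j}-\eta_{j+1}\sum_{l\in B_k}g^l+\zeta,
  \qquad\zeta\sim\cN(0,\sigma^2\mI).
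\end{equation}
If $j=L$, we have instead
\begin{equation}\label{eq:rel2}
  y_L^k=y_L^{k-2^L}-\eta\sum_{l\in B_k}g^l+\zeta,
  \qquad\zeta\sim\cN\bigl(0,\tfrac{\sigma^2}{4L}\mI\bigr).
\end{equation}
In both cases $\zeta$ is fresh. The first term on the right belongs to the earlier
transcript, because $\nu(k-2^j)\ge\min\{j+1,L\}$. The other components of $Y^k$
are obtained from $y_j^k$ by adding the fresh vectors
$m_{j-1}^k,\ldots,m_0^k$, which is post-processing.

Let $S$ and $S'$ differ in entry $i$, and let $c_k$ be the number of $l\in B_k$
with $i_l=i$. Given the earlier transcript, the sum $\sum_{l\in B_k}g^l$ is a
deterministic function of the dataset, and its values on $S$ and $S'$ differ by at
most $2Mc_k$. By (P1), the conditional divergence of order $a$ is at most
\[
  \frac{8a\eta^2M^2c_k^2}{\sigma^2}\ \text{ in case~\eqref{eq:rel1}},
  \qquad
  \frac{8aL\eta^2M^2c_k^2}{\sigma^2}\ \text{ in case~\eqref{eq:rel2}}.
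\]
For a fixed $j$, the blocks $B_k$ with $\nu(k)=j$ are disjoint, and each lies in
one epoch. Hence $\sum_{k:\nu(k)=j}c_k^2\le N\kappa^2$. We sum over the $L$ levels
$j<L$ and the level $j=L$. By (P2), the total divergence is at most
$16a\eta^2M^2\kappa^2NL/\sigma^2\le\rho a$.\qed

\subsection{Proof of Lemma~\ref{lem:utility}}

\paragraph{Entropy.}
Let $h$ denote differential entropy. For a random vector with a density and a
finite second moment, it is well defined and less than $+\infty$. We need three
standard properties of such vectors.
\begin{enumerate}
\item[\bf(H1)] $h(Aa)=h(a)+\ln\lvert\det A\rvert$ for an invertible matrix $A$.
\item[\bf(H2)] If $\zeta$ is independent of $(a,b)$, $\phi$ is measurable, and
$\phi(a,\zeta)$ has a finite second moment, then
\[
  h(a,b+\phi(a,\zeta))\ge h(a,b).
\]
\item[\bf(H3)] If $b$ takes values in $\R^d$, then, for all $c\in\R^d$ and $s>0$,
\[
  h(a,b)\le h(a)+\frac d2\ln(2\pi s^2)+\frac{\E\sqn{b-c}}{2s^2}.
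\]
Equality holds when $b\sim\cN(c,s^2\mI)$ is independent of $a$. The vector $a$ may
be absent.
\end{enumerate}
Property (H1) is a change of variables. For (H2), fix $\zeta$. The map
$(a,b)\mapsto(a,b+\phi(a,\zeta))$ is a measurable bijection that preserves
Lebesgue measure by Fubini's theorem, so it preserves entropy. Averaging over
$\zeta$ cannot decrease entropy, by concavity. Property (H3) says that the
Kullback--Leibler divergence of the law of $(a,b)$ from
$\mathrm{law}(a)\otimes\cN(c,s^2\mI)$ is non-negative.

\paragraph{Lyapunov function.}
Let $\theta=L\sigma^2/\eta$ and $m=(m_0,\ldots,m_{L-1})$, and define
\begin{align*}
  V(z,m)&=\frac1{2\eta}\sqn{z-u}+\frac L{2\eta}\sum_{j=0}^{L-1}\sqn{m_j},\\
  \Psi^k&=(k+1)\bigl(\E F(x^k)-F(u)\bigr)+\E V(z^k,m^k)-\theta\,h(x^k,z^k,m^k).
\end{align*}
The expectations and the entropy are taken over both the samples and the Gaussian
draws. All second moments are finite because $\norm{g^k}\le G$. The initial state
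is a non-degenerate Gaussian vector. Each operation below preserves the existence
of a density and decreases entropy by at most a finite amount, so all the
entropies are finite. We claim that
\begin{equation}\label{eq:onestep}
  \Psi^k\le\Psi^{k-1}+\eta G^2+\theta d\ln\frac{k+1}k
  +\frac{d\sigma^2}{8L\eta}\,\mathbf 1\{2^L\text{ divides }k\}.
\end{equation}
We prove this by following the lines of iteration $k$.

\paragraph{Lines~\ref{line:x}--\ref{line:step}.}
The sample $\xi_{i_k}$ is independent of $(x^k,z^{k-1},m^{k-1})$. So the
conditional expectation of $g^k$ given these variables is a subgradient of $F$ at
$x^k$. The first term of $\Psi$ changes by
\begin{align*}
  \E\bigl[k(F(x^k)-F(x^{k-1}))+F(x^k)-F(u)\bigr]
  &\overset{(a)}\le\E\ip{g^k}{k(x^k-x^{k-1})+x^k-u}\\
  &\overset{(b)}=\E\ip{g^k}{y^{k-1}-u},
\end{align*}
where (a) uses convexity and (b) uses line~\ref{line:x}. Line~\ref{line:step}
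changes $V$ by exactly
\[
  -\ip{g^k}{z^{k-1}-u}+\frac\eta2\sqn{g^k}
  +\sum_{j=0}^{L-1}\Bigl(-\ip{g^k}{m_j^{k-1}}+\frac\eta{2L}\sqn{g^k}\Bigr)
  =-\ip{g^k}{y^{k-1}-u}+\eta\sqn{g^k}.
\]
Hence the first two terms of $\Psi$ together increase by at most $\eta G^2$.

Line~\ref{line:x} applies to $(x,z,m)$ a block-triangular linear map with
determinant $(k/(k+1))^d$. By (H1), the entropy decreases by $d\ln\frac{k+1}k$.
Line~\ref{line:step} shifts $(z,m)$ by a function of $x^k$ and the independent
sample $\xi_{i_k}$. By (H2), the entropy does not decrease. So these lines
increase $\Psi$ by at most $\eta G^2+\theta d\ln\frac{k+1}k$.

\paragraph{Line~\ref{line:refresh}.}
We overwrite the memories one at a time. Let $b$ be the old value of a memory, $b'$
the new value, and $a$ the rest of the state. Apply (H3) with $c=0$ and $s=\sigma$
to $(a,b)$, and its equality case to $(a,b')$. Since
$\theta/(2\sigma^2)=L/(2\eta)$, we get
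\[
  \theta\bigl(h(a,b')-h(a,b)\bigr)\ge\frac L{2\eta}\bigl(\E\sqn{b'}-\E\sqn b\bigr).
\]
The right-hand side is the change in $\E V$. So this line does not increase
$\Psi$.

\paragraph{Line~\ref{line:epoch}.}
When this line is triggered, $\E V$ increases by $d\sigma^2/(8L\eta)$, and the
entropy does not decrease by (H2). This proves~\eqref{eq:onestep}.

\paragraph{Initial and final values.}
Let $c_0=\frac d2\ln(2\pi L\sigma^2)+\frac{Ld}2\ln(2\pi\sigma^2)$. We apply (H3)
to each $m_j^K$ with $(c,s^2)=(0,\sigma^2)$, and then to $z^K$ with
$(c,s^2)=(u,L\sigma^2)$. This gives
$h(x^K,z^K,m^K)\le h(x^K)+c_0+\E V(z^K,m^K)/\theta$, and hence
\begin{equation}\label{eq:final}
  \Psi^K\ge(K+1)\bigl(\E F(x^K)-F(u)\bigr)-\theta h(x^K)-\theta c_0.
\end{equation}
The initialization gives
\begin{gather*}
  h(x^0,z^0,m^0)=h(x^0)+c_0+\frac{(L+1)d}2,\qquad
  \E V(z^0,m^0)=\frac{\sqn{x_{\rm in}-u}}{2\eta}+\frac{\theta(L+1)d}2,\\
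  \E F(x^0)-F(u)\le G\,\E\norm{x^0-u}
  \le\frac{\eta G^2}2+\frac{\sqn{x_{\rm in}-u}}{2\eta}+\frac{\theta d}2,
\end{gather*}
where the last step is Young's inequality. Therefore
\begin{equation}\label{eq:initial}
  \Psi^0\le\frac{\sqn{x_{\rm in}-u}}\eta+\eta G^2+\frac{\theta d}2
  -\theta h(x^0)-\theta c_0.
\end{equation}

\paragraph{Entropy of the last iterate.}
A crude estimate suffices here. For $k<K$, the vector $y^k-x_{\rm in}$ is a sum of
two parts. The first is a combination of subgradients. Its norm is at most
$2\eta GK\le2\sigma K$, because $\sigma\ge\eta G$ by~\eqref{eq:sigma}. The second
is the sum of $z^0-x_{\rm in}$, the draws added on line~\ref{line:epoch}, and the
most recent draw of each memory. It is a centered Gaussian vector whose variance
per coordinate is at most $(K+2)L\sigma^2$. By Minkowski's inequality,
\[
  \bigl(\E\sqn{y^k-x_{\rm in}}\bigr)^{1/2}
  \le2\sigma K+\sigma\sqrt{(K+2)Ld}\le3(K+1)\sigma\sqrt{Ld}.
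\]
The same bound holds for $x^0$, and hence for the average
$x^K=(x^0+y^0+\cdots+y^{K-1})/(K+1)$. Property (H3) with $c=x_{\rm in}$ and
$s^2=9(K+1)^2L\sigma^2$ now gives
\begin{equation}\label{eq:hx}
  h(x^K)-h(x^0)\le d\ln(3K+3)=d\Lambda.
\end{equation}

\paragraph{Conclusion.}
We sum~\eqref{eq:onestep} over $k=1,\ldots,K$ and
use~\eqref{eq:final}--\eqref{eq:hx}. Since $\frac12+\ln(K+1)\le\Lambda$, we obtain
\[
  (K+1)\bigl(\E F(x^K)-F(u)\bigr)
  \le\frac{\sqn{x_{\rm in}-u}}\eta+(K+1)\eta G^2
  +\frac{d\sigma^2}\eta\Bigl(2L\Lambda+\frac N{8L}\Bigr).
\]
Dividing by $K+1$ and substituting~\eqref{eq:sigma} proves~\eqref{eq:utility}.\qed

\subsection{Proof of Lemma~\ref{lem:erm}}

Set $\psi=\varphi+2M\dist$, $G=4M$, $\eta=\tau/K$ and $\kappa=6\cdot2^L/n$, and
define $\sigma$ by~\eqref{eq:sigma}. The number of epochs is $N=4L^3$. Draw
$i_1,\ldots,i_K$ independently and uniformly from $\{1,\ldots,n\}$. Call the
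sequence \emph{bad} if some index occurs more than $\kappa$ times in one epoch. If
it is bad, return $w=x_{\rm in}$. Otherwise, return the output of
Algorithm~\ref{alg}.

The indices do not depend on the data. For every fixed sequence, the procedure is
either constant or $\rho$-zCDP by Lemma~\ref{lem:privacy}. By (P2), it is
$\rho$-zCDP.

The number of occurrences of an index in an epoch is binomial with mean
$\mu=2^L/n\ge L$. By the Chernoff bound, it exceeds $6\mu$ with probability at
most $(e/6)^{6\mu}\le2^{-6L}$. We have $nN\le K$, and $K\le2^{4L}$ because
$4L^3\le8^L$. So the probability $q$ of a bad sequence satisfies
\[
  q\le nN2^{-6L}\le K\cdot K^{-3/2}=K^{-1/2}.
\]

For the analysis, we run Algorithm~\ref{alg} on bad sequences too. With $S$ fixed,
the samples $\xi_{i_k}$ are independent draws from the empirical distribution. So
Lemma~\ref{lem:utility} applies with $F=P+2M\dist$. We have
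$\Lambda\le\ln(24L^32^L)\le4L$, hence $L^2\Lambda\le N$. We also have
$\kappa N=6K/n$. This gives
\[
  \E F(x^K)-F(u)\le\frac{\sqn{x_{\rm in}-u}}\tau
  +\tau G^2\left(\frac1K+\frac{34\cdot36\,d}{\rho n^2}\right).
\]
By~\eqref{eq:penalty}, $F(x^K)-F(u)\ge P(\Pi(x^K))-P(u)\ge0$ for every outcome.
So the last display bounds the contribution to $\E P(w)-P(u)$ of the sequences
that are not bad. The bad sequences contribute at most
\[
  qG\norm{x_{\rm in}-u}\le\frac{\sqn{x_{\rm in}-u}}\tau+\frac{\tau G^2}{4K}.
\]
Adding the two bounds proves the lemma.\qed

\subsection{Proof of Lemma~\ref{lem:prox}}

Let $\mathcal B$ be the ball of radius $M/\lambda$ centered at $c$. Define the
Huber function
\[
  \varphi(x)=\begin{cases}
    \frac\lambda2\sqn{x-c}&x\in\mathcal B,\\[2pt]
    M\norm{x-c}-\frac{M^2}{2\lambda}&x\notin\mathcal B.
  \end{cases}
\]
It is convex and $M$-Lipschitz. Let $P=p_S+\varphi$.

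The projection onto $\mathcal B$ moves a point along the segment toward $c$, so it
maps $\cX$ into $\cX\cap\mathcal B$. Outside $\mathcal B$, both $\varphi$ and
$\frac\lambda2\sqn{\cdot-c}$ have radial slope at least $M$. Hence this projection
increases neither $P$ nor the objective in~\eqref{eq:prox}. The two objectives
agree on $\mathcal B$. It follows that $\hat w\in\mathcal B$, that $\hat w$
minimizes $P$ over $\cX$, and, by strong convexity, that
\begin{equation}\label{eq:growth}
  P(x)-P(\hat w)\ge\frac\lambda2\sqn{x-\hat w}
  \quad\text{for all }x\in\cX\cap\mathcal B.
\end{equation}

Let $L$ be the smallest positive integer with $2^L\ge nL$, so that
$n\le K=\cO(n\log^4(2n))$. Let $J=\lfloor\log_4n\rfloor+1$ and $v_0=c$. For
$l=1,\ldots,J$, run the procedure of Lemma~\ref{lem:erm} from $v_{l-1}$ with
$\tau=16/\lambda$ and privacy parameter $\rho_l=2^{l-J-1}\rho$. Let $v_l$ be the
projection of its output onto $\mathcal B$. Return $w=v_J$.

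Since $\sum_l\rho_l\le\rho$, the procedure is $\rho$-zCDP by (P2). It computes at
most $JK=\cO(n\log^5(2n))$ subgradients. Let $r_l=\E\sqn{v_l-\hat w}$.
Lemma~\ref{lem:erm} and~\eqref{eq:growth} give, with a universal constant $C_1$,
\[
  r_l\le\frac{r_{l-1}}4+2^{J+1-l}\,\frac{C_1M^2\omega(n)}{\lambda^2}.
\]
We unroll this recursion, using $r_0\le M^2/\lambda^2$ and
$4^{-J}\le1/n\le\omega(n)$:
\[
  r_J\le\frac{M^2}{\lambda^2}
  \Bigl(4^{-J}+2C_1\omega(n)\sum_{l=1}^J2^{l-J}\Bigr)
  \le\frac{(1+4C_1)M^2\omega(n)}{\lambda^2}.
\]
This proves the lemma with $C=1+4C_1$.\qed

\subsection{Proof of Lemma~\ref{lem:stab}}

Let $\hat w^{(i)}$ be the minimizer~\eqref{eq:prox} after $\xi_i$ is replaced with
an independent copy. Adding the strong convexity inequalities of the two problems
gives $\lambda\sqn{\hat w-\hat w^{(i)}}\le\frac{2M}n\norm{\hat w-\hat w^{(i)}}$.
So $\norm{\hat w-\hat w^{(i)}}\le2M/(\lambda n)$.

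The point $\hat w^{(i)}$ is independent of $\xi_i$ and has the same law as
$\hat w$. Hence
\[
  \E p(\hat w)=\frac1n\sum_{i=1}^n\E f(\hat w^{(i)},\xi_i)
  \le\E p_S(\hat w)+\frac{2M^2}{\lambda n}.
\]
Finally, $p_S(\hat w)\le p_S(u)+\frac\lambda2\sqn{u-c}$ by~\eqref{eq:prox}, and
$\E p_S(u)=p(u)$.\qed

\end{document}
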